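\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[noabbrev,capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diam}{diam}

\title{On permutation-twisted dot products and sets with few sums of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ and $B$ be $n$-element subsets of a field of characteristic $0$. The set $3AB-3AB$ always has at least $n^2/3$ elements. We show that if it has at most $Kn^2$ elements, then $A$ and $B$ are covered by $K^{O(1)}$ affine copies of a box of at most $K^{O(1)}n$ algebraic integers, in a number field of discriminant at most $K^{O(1)}$. We also prove the conjecture of Carpenter, Defant, and Kravitz that $d$ tuples with distinct entries have $\Omega_d(n^{d+1})$ permutation-twisted dot products. This bound rises to $\Omega(n^{d+r})$ when the entries robustly span $r$ dimensions over $\Q$, and near-equality forces a number field of degree exactly $r$. A parallel result holds for anticoncentration.
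\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$ and a field $\mathbb K$ of characteristic $0$. For $1\leq j\leq d$, let $\ba_j=(a_{j,1},\ldots,a_{j,n})$ be a tuple of distinct elements of $\mathbb K$. The \emph{permutation-twisted dot products} of these tuples form the set
$$\mathcal S(\ba_1,\ldots,\ba_d):=\Big\{\sum_{i=1}^n a_{1,\pi_1(i)}\cdots a_{d,\pi_d(i)}:\pi_1,\ldots,\pi_d\in\mathfrak S_n\Big\}.$$
Carpenter, Defant, and Kravitz \cite{CDK} proved that this set has size $\Omega(n^3)$ when $d=2$, and Pohoata \cite{P} independently did so for real tuples. The former authors conjectured the bound $\Omega_d(n^{d+1})$ for all $d$. For real tuples $\ba,\bb$, let $Q(\ba,\bb)$ be the largest point probability of $\sum_i a_ib_{\pi(i)}$ with $\pi$ uniformly random. Do, Nguyen, Phan, Tran, and Vu \cite{DNPTV} showed that $Q(\ba,\bb)=O(n^{-5/2}\log n)$. Hunter, Pohoata, and Zhu \cite{HPZ} obtained a similar bound. They asked for stronger bounds when the tuples have less structure, and for the right notion of structure.

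Exchanging two entries changes a twisted dot product by a product of two differences. Behind these problems, then, is an inverse sum-product question: which sets have about as few sums of products as possible? Write $AB$ for a product set and $kX$ for a $k$-fold sumset. If $|A|=|B|=n$, then $|3AB-3AB|\geq n^2/3$ (see \cref{lem:star}). Intervals of integers attain this order of magnitude. So do the boxes
$$\OO_F(R):=\{x\in\OO_F:|\sigma x|\leq R\text{ for every embedding }\sigma\colon F\to\C\}$$
in the ring of integers $\OO_F$ of any number field $F$. Our main result says, with polynomial bounds, that there are no other examples.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K\geq2$, and let $A,B\subseteq\mathbb K$ be $n$-element sets with $|3AB-3AB|\leq Kn^2$. Then there are a number field $F\subseteq\mathbb K$ and a real number $R\geq1$ satisfying
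$$|\disc F|\leq K^C\qquad\text{and}\qquad R^{[F:\Q]}\leq K^Cn$$
such that each of $A$ and $B$ is covered by $K^C$ translates of a dilate of $\OO_F(R)$. If $n\geq K^C$, then we may take $F$ to be the field generated by the ratios of the nonzero elements of $A-A$, and the corresponding field for $B$ is the same.
\end{theorem}

The converse holds up to the value of $C$. A field of discriminant at most $K^C$ has degree $r=O(\log K)$ by Minkowski's bound. If $A$ and $B$ lie in dilates of $\OO_F(R)$, then $3AB-3AB$ lies in a dilate of $\OO_F(6R^2)$, which has $2^{O(r)}R^{2r}\leq K^{O(1)}n^2$ elements. Several summands are needed in the hypothesis, since a geometric progression has $|AA-AA|\leq4n^2$. The last assertion of the theorem can fail once $K$ has order $n$, as one sees from $\{x+yt:x,y\in[\sqrt n]\}$ with $t$ transcendental.

\cref{thm:main} has content for $K$ up to a power of $n$, where the degree of $F$ can be of order $\log n$. This is the regime of the fields that Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ} used to disprove the real sum-product conjecture. Boxes in number fields also give sharp examples for the Szemer\'edi--Trotter theorem \cite{Cu}. The closest earlier result that we know is a linear analogue: Couvreur and Z\'emor \cite{CZ}, following \cite{BCZ}, showed that a vector space of functions with small square is close to a Riemann--Roch space on a curve of small genus. See also \cite{KM} on approximate rings and \cite{CDK2} on sets with few subset sums.

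We now return to twisted dot products. Fix $r\geq1$ and $0<\varepsilon\leq1/2$. Call an $n$-tuple \emph{$(r,\varepsilon)$-spread} if no affine $\Q$-subspace of dimension $r-1$ contains $(1-\varepsilon)n$ of its entries. Every tuple of $n\geq3$ distinct entries is $(1,\varepsilon)$-spread, so the case $r=1$ of the next theorem contains the conjecture from \cite{CDK}.

\begin{theorem}\label{thm:support}
There are $c,C>0$, depending only on $d,r,\varepsilon$, such that the following holds. If $\ba_1$ is $(r,\varepsilon)$-spread, then
$$|\mathcal S(\ba_1,\ldots,\ba_d)|\geq cn^{d+r}.$$
Suppose also that $|\mathcal S(\ba_1,\ldots,\ba_d)|\leq Kn^{d+r}$ with $2\leq K\leq n^c$. Then there are a number field $F$ of degree exactly $r$ with $|\disc F|\leq K^C$, and some $R\geq 1$ with $R^r\leq K^Cn$, such that at least $(1-\varepsilon)n$ entries of each tuple are covered by $K^C$ translates of a dilate of $\OO_F(R)$.
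\end{theorem}

The same notion of structure gives an answer to the question from \cite{HPZ}.

\begin{theorem}\label{thm:anti}
There are $c,C>0$, depending only on $r,\varepsilon$, such that the following holds. Let $\ba,\bb\in\mathbb R^n$ each have distinct entries, and let $\ba$ be $(r,\varepsilon)$-spread. Then
$$Q(\ba,\bb)\leq Cn^{-2-r/2}.$$
If $Q(\ba,\bb)\geq n^{-2-r/2}/K$ with $2\leq K\leq n^c$, then $\ba$ and $\bb$ have the structure described in \cref{thm:support}.
\end{theorem}

Both exponents are sharp for every $r$. Fix $F\subseteq\mathbb R$ of degree $r$, and take all entries from $\OO_F(R)$ with $R^r\asymp n$. The twisted dot products lie in $\OO_F(nR^d)$, which has $O(n^{d+r})$ elements. For $d=2$, each conjugate of the random sum has standard deviation $O(\sqrt nR^2)$, so $Q\gg n^{-2-r/2}$.

We prove \cref{thm:main} by bounding heights. By the product formula, a ratio of large height forces certain sums of products to be small at many places. An averaging argument, in the spirit of Chebyshev and of Gallagher's larger sieve \cite{Ga}, shows that most of this smallness comes from primes modulo which $A$ is well distributed. Modulo these primes, $A$ is an approximate ring. The pivot method of \cite{BKT,GK,T} then bounds the size of the whole quotient ring, and hence the height. We run this argument twice, first crudely and then sharply. No form of Freiman's theorem is used.

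\cref{sec:complex} contains the combinatorial preliminaries, and \cref{sec:fields} treats sets of algebraic numbers. We deduce \cref{thm:main} in \cref{sec:zero}, and we prove \cref{thm:support,thm:anti} in \cref{sec:perm}.

\section{Complex Numbers}\label{sec:complex}

We use two standard facts about finite sets in abelian groups \cite{R}.
\begin{itemize}
\item (Ruzsa covering) If $|X+Y|\leq L|Y|$, then $X$ is covered by $L$ translates of $Y-Y$.
\item (Pl\"unnecke--Ruzsa) If $|X_i+Y|\leq L|Y|$ for each $i$, then $|X_1+\cdots+X_k|\leq L^k|Y|$.
\end{itemize}
A sumset is \emph{direct} if each of its elements has only one representation. Our source of growth is the following version of the familiar closest-pair trick.

\begin{lemma}\label{lem:star}
Let $U,V\subseteq\C$ be finite sets with at least two elements. If $\beta$ is a shortest nonzero element of $U-U$ and $|\alpha|\geq\diam V$, then $|\alpha U+\beta V|\geq|U||V|/3$.
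\end{lemma}
\begin{proof}
If $\alpha u+\beta v=\alpha u'+\beta v'$ with $u\neq u'$, then $|u-u'|\leq|\beta|$, so $|u-u'|=|\beta|$. At most three points in the plane are pairwise equidistant, so each sum has at most three representations.
\end{proof}

We write $U*V$ for the set $\alpha U+\beta V$ when $\alpha$ is a longest element of $V-V$.

In this section and the next, fix $K\geq2$ and an $n$-element set $A\subseteq\C$. Put $D:=A-A$, and assume that
\begin{equation}\label{eq:H}
|g_1A+g_2A+g_3A|\leq Kn^2\qquad\text{for all }g_1,g_2,g_3\in D.
\end{equation}
We also assume that $n\geq K^{C_0}$, where $C_0$ is a large absolute constant that is chosen last. The notation $x\lesssim y$ means $x\leq K^{O(1)}y$. Since \eqref{eq:H} is invariant under translation and dilation, we may assume that $0\in A$, so that $A\subseteq D$. Let $\Delta$ and $\delta$ be a longest and a shortest nonzero element of $D$.

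A number has \emph{level $m$} if it is a sum of $O(1)$ products of $m$ elements of $D$; the numbers of level $0$ are the bounded integers. A set has \emph{level $m$} if it lies in $c_1D+\cdots+c_kD$, where $k=O(1)$ and each $c_i$ has level $m-1$. Implied constants may depend on $m$ and on the numbers of terms, which will be absolute constants in every application.

Sums, differences, and unions of boundedly many sets of level $m$ have level $m$. If $U$ and $V$ have levels $i$ and $j$, then $U*V$ has level $i+j$. When $1\in D$, anything of level $m$ also has level $m+1$. Define $X_1:=A$ and $X_{m+1}:=X_m*A$. Then $X_m$ has level $m$ and $|X_m|\gg n^m$. No set of level $m$ is much larger.

\begin{lemma}\label{lem:level}
Every set of level $m$ has size $\lesssim n^m$.
\end{lemma}
\begin{proof}
The set $X_2=\Delta A+\delta A$ satisfies $|gA+X_2|\leq3K|X_2|$ for all $g\in D$. The Pl\"unnecke--Ruzsa inequality gives the case $m=2$. If $U$ has level $1$, then $U*A$ has level $2$, which gives the case $m=1$.

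By Ruzsa covering, every set of level $1$ is covered by $\lesssim1$ translates of $D$. Likewise, for $g\in D$, the set $gD$ is covered by $\lesssim1$ translates of $X_2-X_2=\Delta D+\delta D$. Put $W_m:=\sum_{i=0}^{m-1}\Delta^i\delta^{m-1-i}D$. It follows that $W_m+W_m$ is covered by $\lesssim1$ translates of $W_m$, and that $gW_m$ is covered by $\lesssim1$ translates of $W_{m+1}$. By induction, every set of level $m$ is covered by $\lesssim1$ translates of $W_m$. Finally, $|W_m|\leq|D|^m\lesssim n^m$.
\end{proof}

For $2\leq s\leq n$, let $A_s$ be an $s$-element subset of $A$ of least diameter, and call this diameter $\epsilon_s$.

\begin{lemma}\label{lem:cluster}
Every set $E$ of level $2$ with $\diam E\leq3\epsilon_s|\Delta|$ has size $\lesssim sn$, uniformly in $s$.
\end{lemma}
\begin{proof}
An open disc of radius $\epsilon_s/2$ contains fewer than $s$ points of $A$. Hence a maximal $\epsilon_s/2$-separated subset $A^*\subseteq A$ has at least $n/s$ elements. The sum $(7\Delta)A^*+E$ is direct and has level $2$.
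\end{proof}

\section{Number Fields}\label{sec:fields}

In this section we assume in addition that $1\in D$ and that $F:=\Q(D)$ is a number field. Let $r$ be its degree, on which we have no bound at first.

An \emph{infinite place} $v$ is one of the $r$ embeddings $\sigma\colon F\to\C$, with $|x|_v:=|\sigma x|$. A \emph{finite place} $v$ is a nonzero prime ideal of $\OO_F$, of norm $N_v$, with $|x|_v:=N_v^{-\operatorname{ord}_v x}$. The product formula says that $\prod_v|x|_v=1$ for $x\neq0$. For a nonzero vector $\bx$, put
$$\|\bx\|_v:=\max_i|x_i|_v,\qquad h(\bx):=\sum_v\log\|\bx\|_v,\qquad h(x):=h(1,x).$$
Note that we do not divide by $r$. We have $h(x^j)=|j|h(x)$, $h(xx')\leq h(x)+h(x')$, and $h(x+x')\leq h(x)+h(x')+r\log2$.

Let $\rho_v$ and $\mu_v$ be the maximum and the minimum of $|g|_v$ over nonzero $g\in D$. For finite $v$, the relation $|a-a'|_v<\rho_v$ divides $A$ into at most $N_v$ \emph{classes}. Let $\kappa_vn$ be the size of the largest class. Call $v$ \emph{good} if it is finite and $\kappa_v\leq n^{-1/3}$, and \emph{bad} otherwise. Only finitely many places are bad.

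If $\Sigma$ is a set of finite places with $\sum_{v\in\Sigma}\kappa_v<1$, then some $b\in D$ has $|b|_v=\rho_v$ for all $v\in\Sigma$. To \emph{normalize at $\Sigma$} is to divide $A$ by $b$, and hence to divide everything of level $m$ by $b^m$. Afterwards $1\in D$, and $\rho_v=1$ for $v\in\Sigma$. We normalize at a single infinite place in the same way.

\subsection{Quotient rings}

Bars denote images in a quotient ring.

\begin{lemma}[Pivoting]\label{lem:pivot}
Let $X$ have level $m$, with $|X|\gg n^m$. There is $C_1=O(1)$ such that the following holds. Let $\Sigma$ be a finite nonempty set of finite places with
\begin{equation}\label{eq:rare}
\sum_{v\in\Sigma}\kappa_v\leq K^{-C_1},
\end{equation}
and normalize at $\Sigma$. Let $\Lambda\supseteq D$ be a subring of $F$ that is integral at every place of $\Sigma$, and in which each element that is a unit at every place of $\Sigma$ is invertible. If an ideal $I\subseteq\Lambda$ contains a nonzero element of $X-X$, then the subring of $\Lambda/I$ generated by $\overline D$ has size $\lesssim|\overline X|$.
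\end{lemma}
\begin{proof}
We first show that every set $W$ of level $2m+1$ has $|\overline W|\lesssim|\overline X|$. Translate a largest fiber of $X\to\overline X$ by one of its own elements. This gives a set $U\subseteq I$ of level $m$ with $|U|\geq\max(2,|X|/|\overline X|)$. The set $E:=U*X_{m+1}$ lies in $I$, so
$$|\overline W|\cdot\frac{n^{2m+1}}{|\overline X|}\ll|\overline W||E|\leq|W+E|\lesssim n^{2m+1},$$
as required.

Let $\Xi$ be the set of all $\overline c/\overline u$, where $c\in X-X$ and $u\in D$ is a unit of $\Lambda$. Suppose that $\xi$ lies in $\Xi$ or in $\overline D$, or is a sum, difference, or product of two elements of $\Xi$. Then $\xi=\overline c/\overline u$ with $c$ of level $2m$ and $u$ a unit of level $2$. Therefore
$$|\overline X+\xi\overline A|=|\overline{uX+cA}|\leq L|\overline X|$$
for some $L=K^{O(1)}$. By Cauchy--Schwarz, the equation $q+\xi\overline a=q'+\xi\overline{a'}$ has at least $|\overline X|n^2/L$ solutions with $q,q'\in\overline X$ and $a,a'\in A$. By \eqref{eq:rare}, the difference $a-a'$ is a nonunit in at most $|\overline X|n^2K^{-C_1}$ of them. Choose $C_1$ so that $K^{C_1}\geq2L$. Then $a-a'$ is a unit in at least $|\overline X|n^2/(2L)$ solutions.

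In particular $\xi\in\Xi$, so $\Xi$ is a subring containing $\overline D$. A quadruple $(q,q',a,a')$ with $a-a'$ a unit determines $\xi$, so $|\Xi|\leq2L|\overline X|$.
\end{proof}

The ring generated by $D$ may be far from integrally closed. Fortunately, this does not affect the index of a principal ideal.

\begin{lemma}\label{lem:norm}
Let $y\neq0$ have level $m$, let $0\neq g\in D$, and put $w:=y/g$ and $X:=X_m\cup\{0,y\}$. If $\Sigma$ satisfies \eqref{eq:rare} and $|w|_v\leq\rho_v^{m-1}$ for all $v\in\Sigma$, then
$$\prod_{v\in\Sigma}\frac{\rho_v^{m-1}}{|w|_v}\lesssim\frac{|X+wA|}{n}.$$
\end{lemma}
\begin{proof}
We may assume that $\Sigma$ is nonempty, and we normalize at $\Sigma$. Let $\Lambda$ be the localization of $\mathbb Z[D,w]$ at its elements that are units at every place of $\Sigma$. Every nonzero ideal of a subring of $F$ contains a positive integer, and so has finite index. Thus $\Lambda/w\Lambda$ is finite. In a finite ring the inverse of a unit is one of its powers, so $\overline D$ generates $\Lambda/w\Lambda$. Since $y\in w\Lambda$ and $wA\subseteq w\Lambda$, \cref{lem:pivot} gives
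$$|\Lambda/w\Lambda|\lesssim|\overline X|\leq|X+wA|/n.$$

Now put $\Lambda':=\Lambda\OO_F$. Since $\Lambda$ spans $F$ over $\Q$, we have $N\Lambda'\subseteq\Lambda$ for some positive integer $N$. Hence $[\Lambda':\Lambda]=[w\Lambda':w\Lambda]$ is finite, and so $|\Lambda/w\Lambda|=|\Lambda'/w\Lambda'|$. The ring $\Lambda'$ contains $\OO_F$ and is integral at $\Sigma$. By the Chinese Remainder Theorem, $|\Lambda'/w\Lambda'|\geq\prod_{v\in\Sigma}|w|_v^{-1}$.
\end{proof}

\begin{lemma}\label{lem:good}
If $y\neq0$ has level $m$, then the sum $\sum_{v\text{ good}}\log(\rho_v^m/|y|_v)$ has $O(1)$ nonzero terms and is $O(\log n)$.
\end{lemma}
\begin{proof}
Each nonzero term is at least $\log N_v\geq\frac13\log n$. Any set $\Sigma$ of at most $n^{1/6}$ good places satisfies \eqref{eq:rare}. Apply \cref{lem:norm}, with $g$ the element that normalizes at $\Sigma$. Since $|X+wA|\leq|X|n\lesssim n^{m+1}$, the terms indexed by $\Sigma$ sum to $O(\log n)$. Thus $\Sigma$ indexes only $O(1)$ nonzero terms. As $\Sigma$ was arbitrary, there are only $O(1)$ nonzero terms altogether, and we can take $\Sigma$ to index all of them.
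\end{proof}

\subsection{A crude height bound}

At a bad place we have an inequality of Liouville type.

\begin{lemma}\label{lem:bad}
If $v$ is bad and $y\neq0$ has level $m$, then $|y|_v\geq\rho_v^m(\mu_v/\rho_v)^{4m+4}$.
\end{lemma}
\begin{proof}
Rescale so that $1\in D$ and $\rho_v=1$, and write $\mu:=\mu_v$. There is a set $A'\subseteq A$ with $|A'|\geq n^{2/3}$ whose $v$-diameter is less than $1$ if $v$ is finite, and at most $1/10$ if $v$ is infinite. (In the infinite case, use the pigeonhole principle.) The number $\mu$ obeys the same bound as this diameter. Put $X:=X_m\cup\{0,1,y\}$, and let $N(t)$ count the $z\in X-X$ with $|z|_v\leq t$. We claim that
\begin{equation}\label{eq:growth}
N(t/\mu^2)\geq n^{1/2}N(t)\qquad\text{whenever }|y|_v\leq t\leq\mu^2.
\end{equation}
If $|y|_v\leq\mu^{4m+4}$, then $2m+2$ applications of \eqref{eq:growth} give $|X-X|\geq n^{m+1}$, contrary to \cref{lem:level}. So it suffices to prove the claim.

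Choose $z\in X-X$ with $|z|_v$ minimal subject to $|z|_v\geq t/\mu^2$. Let $X^*\subseteq X$ be a maximal subset whose pairwise $v$-distances are at least $|z|_v$. By the choice of $z$, each point of $X$ lies within $t/\mu^2$ of a point of $X^*$. Hence $|X^*|\geq|X|/N(t/\mu^2)$.

Let $U:=\{u\in X-X:|u|_v\leq t\}$, which contains $0$ and $y$, and put $E:=U*A$. Differences of elements of $E$ have $v$-size at most $t$ if $v$ is finite, and at most $4t$ if $v$ is infinite. Nonzero differences in $zA'$ have size at least $t/\mu$. They have size less than $|z|_v$ if $v$ is finite, and at most $|z|_v/10$ if $v$ is infinite. In either case, the sum $X^*+zA'+E$ is direct. It has level $m+1$, so
$$\frac{n^m}{N(t/\mu^2)}\cdot n^{2/3}\cdot N(t)n\lesssim n^{m+1}.$$
This proves \eqref{eq:growth}.
\end{proof}

The next lemma says that a random linear combination is rarely much smaller than its terms.

\begin{lemma}[Averaging]\label{lem:avg}
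Let $U\subseteq F$ be finite, let $0\neq g\in U-U$, and let $\eta$ be the maximum of $h(g'/g)$ over $g'\in U-U$. For a nonzero vector $\bx$ over $F$, put
$$y:=y_0+\sum_ix_i(u_i-u_i')\qquad\text{and}\qquad\lambda_v:=\log^+\frac{\|\bx\|_v|g|_v}{|y|_v}\in[0,\infty].$$
Here the $u_i,u_i'$ are independent uniform elements of $U$, and $y_0$ is an element of $F$ independent of them. Then $\PP(\lambda_v>\eta)\ll1/|U|$ for each $v$. Moreover, for any finite set of places and any numbers $T_v\geq0$,
$$\mathbb E\sum_v\min(\lambda_v,T_v)\ll\eta+\frac1{|U|}\sum_vT_v.$$
The implied constants are absolute, and do not depend on the length of $\bx$.
\end{lemma}
\begin{proof}
Let $u,u'$ be independent uniform elements of $U$. For all $z\in F$ and $\tau>0$, we have
$$\PP(|u-u'+z|_v<\tau)\ll\PP(|u-u'|_v<\tau).$$
To see this, partition into cells: open balls of radius $\tau$ if $v$ is finite, and squares of side $\tau/2$ if $v$ is infinite. On the left-hand event, the cell of either of $u,u'$ determines the cell of the other up to $O(1)$ choices. By Cauchy--Schwarz, its probability is at most a constant times the probability that $u$ and $u'$ share a cell.

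Choose $i$ with $|x_i|_v=\|\bx\|_v$, and condition on everything but $u_i,u_i'$. For $t\geq0$ we obtain
$$\PP(\lambda_v>t)\ll\PP\big(|u-u'|_v<e^{-t}|g|_v\big).$$
For $t=\eta$, the last event forces $u=u'$, which gives the first assertion. For the second, integrate over $0\leq t\leq T_v$ and sum over $v$. The event $u=u'$ contributes $\sum_vT_v/|U|$. Each pair $u\neq u'$ contributes at most $\sum_v\log^+|g/(u-u')|_v\leq\eta$.
\end{proof}

When $y\neq0$, the product formula gives
\begin{equation}\label{eq:product}
h(\bx)=\sum_v\log\frac{\|\bx\|_v|g|_v}{|y|_v}.
\end{equation}

\begin{proposition}\label{prop:crude}
All nonzero $g,g'\in D$ satisfy $h(g'/g)=O(\log n)$.
\end{proposition}
\begin{proof}
Among these ratios and the number $2$, choose one of largest height $h_0$. Write it as $x/x'$, where $x$ and $x'$ have level $1$. Note that $h_0\geq r\log2$.

Apply \cref{lem:avg} with $U=X_2$, with $y_0=0$, and with $\bx=(x^ix'^{\,m-i})_{0\leq i\leq m}$, where $m$ is a constant to be chosen. Then $h(\bx)=mh_0$, and $y$ has level $m+2$. Each element of $U-U$ has the form $\Delta g_1+\delta g_2$ with $g_1,g_2\in D$, and its quotient by $\Delta^2$ has height at most $4h_0$. Hence $\eta\leq8h_0$.

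If $y\neq0$ and $v$ is bad, then \cref{lem:bad} shows that $\lambda_v\leq T_v:=C_m\log(\rho_v/\mu_v)$ for a suitable constant $C_m$. (Here we use that $\rho_v/\mu_v\geq10$ at infinite places.) Also
$$\sum_v\log(\rho_v/\mu_v)\leq\sum_{0\neq g\in D}\ \sum_v\big|\log|g|_v\big|\leq2|D|h_0\lesssim nh_0.$$
Since $|U|\geq n^2/3$, it follows that $\sum_{v\text{ bad}}T_v\leq|U|h_0$. We have $\PP(y=0)\leq1/|U|$. So by \cref{lem:avg} and Markov's inequality, there is an outcome with $y\neq0$ and $\sum_{v\text{ bad}}\lambda_v\leq C_2h_0$, where $C_2$ does not depend on $m$.

At good places, $\|\bx\|_v|g|_v\leq\rho_v^{m+2}$. Thus \eqref{eq:product} and \cref{lem:good} give $mh_0\leq C_2h_0+O_m(\log n)$. Take $m=\lceil C_2\rceil+1$.
\end{proof}

\subsection{The sharp height bound}

Taking powers turns the crude bound into one that does not involve $n$.

\begin{lemma}\label{lem:small}
We have $r=O(\log K)$. Moreover, let $2\leq s\leq n^{1/4}$, and let $g,g'$ be nonzero elements of $A_s-A_s$. Then $(g'/g)D$ is covered by $\lesssim s$ translates of $D$, and $h(g'/g)=O(\log(Ks))$.
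\end{lemma}
\begin{proof}
Suppose that $\xi\in F^\times$ and that $\xi D$ is covered by $T$ translates of $D$, where $K\leq T\leq\sqrt n$. Put $j:=\lfloor\log n/(2\log T)\rfloor\geq1$. Then $|A+\xi^jA|\leq T^j|D+D|<n^2$, so $\xi^j$ is a ratio of nonzero elements of $D$. \cref{prop:crude} gives $jh(\xi)=O(\log n)$, that is, $h(\xi)=O(\log T)$.

Taking $\xi=2$ and $T=K^{O(1)}$ bounds $r$. Next, \cref{lem:cluster} gives $|gA+g'D|\lesssim sn$. Ruzsa covering then gives the covering statement, and we may take $\xi=g'/g$.
\end{proof}

\begin{lemma}\label{lem:large}
For each constant $C'$ there is $M=K^{O(1)}$ such that the finite places with $N_v>M$ and $\kappa_v>1/n$ satisfy $\sum_v\kappa_v^2\leq K^{-C'}$.
\end{lemma}
\begin{proof}
Let $s$ be a large fixed power of $K$, rounded to an integer. The bounds $\lesssim$ below are uniform in $s$. By \cref{lem:small}, we can choose $M=K^{O(1)}$ so that $\log M$ exceeds the height of every ratio of nonzero elements of $A_s-A_s$. Fix $v$ with $N_v>M$ and $\kappa_v>1/n$, and normalize at $v$. All nonzero elements of $A_s-A_s$ have the same $v$-size $t$, since a nonzero number that is not a unit at $v$ has height at least $\log N_v$.

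Let $A'$ be a largest class. Differences in $A_s*A'$ have $v$-size less than $t$, so the sum $A_s+(A_s*A')$ is direct. It has level $2$ and Euclidean diameter at most $3\epsilon_s|\Delta|$. \cref{lem:cluster} gives $s^2|A'|\lesssim sn$, that is, $\kappa_v\lesssim1/s$.

For large $s$, we may therefore apply \cref{lem:pivot} with $\Sigma=\{v\}$ and $X=A$, taking $\Lambda$ to be the local ring at $v$ and $I$ its maximal ideal. If $v$ lies above the rational prime $p$, then we get $p\lesssim|\overline A|$. Since $|\overline A||A'|\leq|A+A|\lesssim n$, we conclude that $\kappa_v\lesssim1/p$. At most $r$ places lie above each $p$, so
$$\sum_v\kappa_v^2\lesssim s^{-1/2}\,r\sum_pp^{-3/2}.$$
This is at most $K^{-C'}$ when $s$ is large enough.
\end{proof}

\begin{proposition}\label{prop:sharp}
Every nonzero vector $\bg=(g_1,g_2,g_3)\in D^3$ satisfies $h(\bg)\leq\log n+O(\log K)$.
\end{proposition}
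\begin{proof}
Let $C_1$ be the constant in \eqref{eq:rare} for numbers $y$ of level $2$ with at most four terms. Choose $M$ as in \cref{lem:large}, so that the sum there is at most $K^{-C_1}/10$. Call $v$ \emph{large} if it is finite with $N_v>M$, and \emph{small} otherwise. There are at most $r(M+1)$ small places. Let $s=K^{O(1)}$ be a large constant multiple of $r\lceil M+1\rceil$.

Apply \cref{lem:avg} with $U=A_s$ and $\bx=\bg$, and with $y_0=g(a-a')$ for independent uniform $a,a'\in A$. Then $\eta=O(\log K)$ by \cref{lem:small}. Put
$$w:=\frac yg=a-a'+\sum_{i=1}^3g_i\frac{u_i-u_i'}{g},\qquad\Sigma:=\{v\text{ large}:|w|_v<\rho_v\}.$$
Each of the following events has probability at least $4/5$.
\begin{enumerate}
\item We have $\lambda_v\leq\eta$ at every small place. In particular, $y\neq0$.
\item We have $\sum_{v\text{ small}}\min(\lambda_v,\eta)=O(\log K)$.
\item The places $v\in\Sigma$ with $\kappa_v>1/n$ satisfy $\sum_v\kappa_v\leq K^{-C_1}/2$.
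\end{enumerate}
The first two follow from \cref{lem:avg}. For the third, conditioning on everything but $a$ shows that $\PP(v\in\Sigma)\leq\kappa_v$, and we apply Markov's inequality. Fix an outcome in which all three events hold.

The places $v\in\Sigma$ with $\kappa_v=1/n$ are good and satisfy $|y|_v<\rho_v^2$. By \cref{lem:good}, there are $O(1)$ of them. Hence $\Sigma$ satisfies \eqref{eq:rare}. In \eqref{eq:product}, the small places contribute at most $O(\log K)$, and the large places outside $\Sigma$ contribute at most $0$. By \cref{lem:norm},
$$h(\bg)\leq O(\log K)+\sum_{v\in\Sigma}\log\frac{\rho_v}{|w|_v}\leq O(\log K)+\log\frac{|X+wA|}{n},$$
where $X$ has level $2$. By \cref{lem:small}, the set $wA$ is covered by $\lesssim1$ translates of $(a-a')D+g_1D+g_2D+g_3D$. Thus $|X+wA|\lesssim n^2$, which finishes the proof.
\end{proof}

\subsection{Boxes and the discriminant}

A \emph{box} is a set $\BB=\{x\in\mathfrak a:|\sigma x|\leq R_\sigma\text{ for all }\sigma\}$, specified by a fractional ideal $\mathfrak a$ and positive radii with $R_\sigma=R_{\overline\sigma}$. Its \emph{volume} is $V:=\prod_\sigma R_\sigma/N\mathfrak a$. Its \emph{dual} $\BB^*$ has ideal $(\mathfrak{ad})^{-1}$ and radii $1/R_\sigma$, where $\mathfrak d$ is the different. Put
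$$\theta(\BB):=\sum_{x\in\mathfrak a}\exp\Big(-\pi\sum_\sigma|\sigma x|^2/R_\sigma^2\Big).$$
Poisson summation gives the Riemann--Roch formula $\theta(\BB)=V|\disc F|^{-1/2}\theta(\BB^*)$; see \cite{GS}.

Tile $F\otimes\mathbb R$ by products of intervals and squares of side $R_\sigma/2$. Each tile contains at most $|\BB|$ points of $\mathfrak a$. It follows that $\theta(\BB)$ and $|\BB|$ agree within a factor of $2^{O(r)}$, and that doubling the radii multiplies $|\BB|$ by at most $2^{O(r)}$. Tiles of side $1/2$ contain at most one algebraic integer each, so $|\OO_F(R)|\leq2^{O(r)}R^r$ for $R\geq1$. By \cref{lem:small}, all of these factors $2^{O(r)}$ are $\lesssim1$.

\begin{proposition}\label{prop:box}
We have $|\disc F|\lesssim1$, and $A$ is covered by $\lesssim1$ translates of a dilate of $\OO_F(R)$, for some $R\geq1$ with $R^r\lesssim n$.
\end{proposition}
\begin{proof}
If $F\subseteq\mathbb R$, then $|\Delta/\delta|\geq n-1$. Otherwise $|\Delta/\delta|^2\gg n$ by packing, and the inclusion $F\subseteq\C$ and its conjugate are two different places. In either case, $h(\Delta,\delta)\geq\log n-O(1)$.

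For $a\in A$, let $f_v(a):=\log^+\big(|a|_v/\|(\Delta,\delta)\|_v\big)$, rounded up to an integer when $v$ is infinite. By \cref{prop:sharp},
$$\sum_vf_v(a)\leq h(a,\Delta,\delta)-h(\Delta,\delta)+r=O(\log K).$$
At a finite place, $f_v(a)$ is a multiple of $\log N_v$. The sum of $\exp(-2\sum_vf_v)$ over all possible vectors $(f_v)$ is therefore at most $\zeta(2)^r(1-e^{-2})^{-r}\leq2^r$. So only $\lesssim1$ vectors occur, and one of them is shared by a set $A'\subseteq A$ with $|A'|\gtrsim n$. Since $h(\Delta,\delta)\leq\log n+O(\log K)$, the set $A'$ lies in a box $\BB$ of volume $V\lesssim n$.

To bound the discriminant, we argue as in Clifford's theorem (compare \cite{Gr}). Suppose that $|\BB^*|\geq2$. The set $\BB^**\BB$ lies in the box with ideal $\mathfrak d^{-1}$ and radii $4$. Riemann--Roch for $\OO_F(1)$ shows that this box has $\lesssim|\disc F|^{1/2}$ points. Riemann--Roch for $\BB$ and \cref{lem:star} now give
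$$|\BB|^2\lesssim V|\disc F|^{-1/2}|\BB^*||\BB|\lesssim V\lesssim n,$$
which contradicts $|\BB|\gtrsim n$. Thus $|\BB^*|=1$, and Riemann--Roch gives $|\disc F|^{1/2}\lesssim V/|\BB|\lesssim1$.

Define $R$ by $R^r=V|\disc F|^{1/2}$. By Minkowski's theorem, some nonzero $\gamma\in\mathfrak a^{-1}$ has $|\sigma\gamma|\leq R/R_\sigma$ for all $\sigma$. Then $\gamma A'\subseteq\OO_F(R)$, and in particular $R\geq1$. Since $|A+A'|\lesssim|A'|$, the set $A$ is covered by $\lesssim1$ translates of $A'-A'\subseteq\gamma^{-1}\OO_F(2R)$.
\end{proof}

\section{Fields of characteristic $0$}\label{sec:zero}

We now prove \cref{thm:main}. The field generated by $A\cup B$ embeds into $\C$, so we may take $\mathbb K=\C$. If $n$ is less than a fixed power of $K$, then $F=\Q$ and $R=1$ work, so assume otherwise. Call a set \emph{basic} if it is a dilate of $A$ by an element of $B-B$, or a dilate of $B$ by an element of $A-A$. We will use only the following consequence of the hypothesis:
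\begin{equation}\label{eq:basic}
\text{every sum of three basic sets has at most }Kn^2\text{ elements.}
\end{equation}

\medskip
\noindent{\bf Step 1: Reduction to one set.} The set $A*B$ is a sum of two basic sets and has at least $n^2/3$ elements. By the Pl\"unnecke--Ruzsa inequality, every sum of $O(1)$ basic sets has size $\lesssim n^2$. Let $\Delta_A,\delta_A$ be a longest and a shortest nonzero element of $A-A$, and define $\Delta_B,\delta_B$ likewise. If $|\delta_B\Delta_A|\geq|\delta_A\Delta_B|$, then the sum of $(3\Delta_A)B$ and $\delta_BA+\delta_AB$ is direct, so $|\delta_BA+\delta_AB|\lesssim n$. The opposite case is symmetric.

After translating and dilating the two sets, we may therefore assume that $0\in A$, that $1\in D=A-A$, and that $|A+B|\lesssim n$. Then $A$ is covered by $\lesssim1$ translates of $B-B$, and $B$ is covered by $\lesssim1$ translates of $D$. The first covering shows that $A$ satisfies \eqref{eq:H}, with $K^{O(1)}$ in place of $K$.

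\medskip
\noindent{\bf Step 2: Algebraicity.} Suppose that some $t\in D$ is transcendental. Consider the $\Q$-algebra generated by the nonzero elements of $D$ and their inverses. For all but finitely many integers $N$, it has a homomorphism $\phi$ to $\overline\Q$ with $\phi(t)=N$ (see \cite[Proposition 5.23]{AM}). The set $\phi(A)$ has $n$ elements and still satisfies \eqref{eq:H}. So \cref{prop:crude} gives $\log N=O(\log n)$, which is false for large $N$.

Hence $F:=\Q(D)$ is a number field, and \cref{prop:box} gives the required bounds and the covering of $A$. Since $B$ is covered by $\lesssim1$ translates of $D$, doubling $R$ gives the covering of $B$.

\medskip
\noindent{\bf Step 3: The two fields agree.} Some $B'\subseteq B$ with $|B'|\gtrsim n$ has $B'-B'\subseteq F$. The set $A*B'$ lies in a translate of $F$ and has size $\gtrsim n^2$. If some $g\in B-B$ were outside $F$, then the sum $(A*B')+gA$ would be direct, of size $\gtrsim n^3$. This contradicts \eqref{eq:basic}. Thus all ratios of nonzero elements of $B-B$ lie in $F$. By symmetry they generate $F$, and the proof of \cref{thm:main} is complete.

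\section{Twisted Dot Products}\label{sec:perm}

In this section, implied constants may depend on $d,r,\varepsilon$, and we may assume that $n$ is large. As before, we may take $\mathbb K=\C$. Dimensions and spans are over $\Q$.

\subsection{The number of values}

We choose transpositions greedily, following the method of Erd\H os and Heilbronn \cite{EH}. We need one consequence of a theorem of Matolcsi and Ruzsa \cite[Theorem 1.5]{MR}. If a finite subset $T$ of a $\Q$-vector space has affine dimension at least $t$, then
\begin{equation}\label{eq:MR}
|\ell T|\geq(|T|-t)\binom{\ell+t-1}{t}\qquad\text{for all }\ell\geq1.
\end{equation}
(Their theorem treats dimension exactly $t$, to which we reduce by a generic projection.)

\begin{lemma}\label{lem:greedy}
Fix $k\geq1$. There are sets $A_1,\ldots,A_d$ of equal size at least $(1-\varepsilon)n$, with $A_i$ consisting of entries of $\ba_i$, such that the $k$-fold sumset
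$$T:=k\big((A_1-A_1)\cdots(A_d-A_d)\big)$$
satisfies $|\mathcal S(\ba_1,\ldots,\ba_d)|\gg_{k,t}n^t|T|$ for each fixed $t$ with $1\leq t\leq\dim T$.
\end{lemma}
\begin{proof}
A \emph{move} selects two distinct unused entries $a_i,a_i'$ from each tuple $\ba_i$. Its \emph{value} is
$$w=(a_1-a_1')(a_2\cdots a_d-a_2'\cdots a_d').$$
If we put the entries $a_i$ in one position and the entries $a_i'$ in another, then exchanging $a_1$ and $a_1'$ changes the twisted dot product by $-w$. Start with $Z_0:=\{0\}$, and make $J:=\lfloor\varepsilon n/2\rfloor$ moves. At step $j$, choose the move whose value $w$ maximizes
$$\psi_j(w):=|(Z_j+w)\setminus Z_j|.$$
Call this maximum $u_j$, and put $Z_{j+1}:=Z_j\cup(Z_j+w)$. Then $|\mathcal S(\ba_1,\ldots,\ba_d)|\geq|Z_J|$. Let $A_i$ be the set of entries of $\ba_i$ that are never used.

Consider a nonzero product $\prod_i(a_i-a_i')$ with $a_i,a_i'\in A_i$. Expand the factors with $i\geq2$ into $2^{d-1}$ monomials, whose signs sum to zero. Subtract from each monomial a fixed product $a_2''\cdots a_d''$, where $a_i''\in A_i\setminus\{a_i,a_i'\}$. This writes the product as a signed sum of $2^{d-1}$ values of moves, all of which are available at every step. The function $\psi_j$ is even and subadditive, so $\psi_j\leq k'u_j$ on $T$, where $k':=2^{d-1}k$. In particular $u_j\geq1$.

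Put $\ell:=\lfloor|Z_j|/(2k'u_j)\rfloor$. If $\ell=0$, then $u_j\gg|Z_j|$. Otherwise each element of $\ell T$ has at least $|Z_j|/2$ representations in $Z_j-Z_j$. Then $|\ell T|\leq2|Z_j|$, and \eqref{eq:MR} gives $\ell^t|T|\ll|Z_j|$. In both cases,
$$|Z_{j+1}|-|Z_j|=u_j\gg|Z_j|\min\big(1,(|T|/|Z_j|)^{1/t}\big).$$
Since $|T|\leq n^{2dk}$, we reach $|Z_j|\geq|T|$ after $O(\log n)$ steps. Each later step increases $(|Z_j|/|T|)^{1/t}$ by $\Omega(1)$.
\end{proof}

\begin{proof}[Proof of \cref{thm:support}]
Apply \cref{lem:greedy} with $k=6\cdot3^{d-2}$. Translate each $A_i$ to contain $0$, which does not change $T$. Fix $i\geq2$. Starting from $U=3A_1A_i-3A_1A_i$, replace $U$ by $U*A_j$ for each $j\notin\{1,i\}$ in turn. Each replacement at most triples the number of summands, so the final set lies in $T$. By \cref{lem:star},
\begin{equation}\label{eq:T}
|T|\gg n^{d-2}|3A_1A_i-3A_1A_i|\gg n^d.
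\end{equation}
The span $V$ of $A_1-A_1$ has dimension at least $r$, so $\dim T\geq r$. This proves the lower bound.

Now suppose that $|\mathcal S(\ba_1,\ldots,\ba_d)|\leq Kn^{d+r}$ with $2\leq K\leq n^c$. Then $\dim T=r$, since otherwise we could take $t=r+1$ in \cref{lem:greedy}. Also $|T|\ll Kn^d$, so \eqref{eq:T} gives $|3A_1A_i-3A_1A_i|\ll Kn^2$. \cref{thm:main} supplies the coverings, with the same field $F$ for every $i$.

The set $A_1$ lies in an affine line over $F$, so $[F:\Q]\geq r$. On the other hand, multiplication by any nonzero element of $(A_2-A_2)\cdots(A_d-A_d)$ maps $V$ onto the span of $T$. Hence $\dim V=r$, and $V$ is stable under the ratios of nonzero elements of $A_2-A_2$. These ratios generate $F$, so $[F:\Q]\leq r$.
\end{proof}

\subsection{Anticoncentration}

We use the inverse theorem of Do, Nguyen, Phan, Tran, and Vu.

\begin{theorem}[\cite{DNPTV}]\label{thm:DNPTV}
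Fix $C>0$ and $0<\gamma<1$. If $\ba,\bb\in\mathbb R^n$ satisfy $Q(\ba,\bb)\geq n^{-C}$, then there is a proper symmetric generalized arithmetic progression $P$, of rank $t=O_{C,\gamma}(1)$ and size $O_{C,\gamma}\big(Q(\ba,\bb)^{-1}n^{-t/2}\big)$, that contains $(a_i-a_j)(b_k-b_l)$ for at least $(1-\gamma)n^4$ quadruples $(i,j,k,l)$.
\end{theorem}

\begin{proof}[Proof of \cref{thm:anti}]
We may assume that $Q(\ba,\bb)\geq n^{-3-r}$. Put $\tau:=\varepsilon/5$, and apply \cref{thm:DNPTV} with $\gamma=\tau^2$. By averaging over $j$ and $l$ and then translating the tuples, we may assume that $ab\in P$ for at least $(1-\tau^2)n^2$ pairs of entries $(a,b)$. Call such entries \emph{neighbors}. Let $A_0$ and $B_0$ consist of the entries of $\ba$ and of $\bb$ that have at least $(1-\tau)n$ neighbors. Each of these sets has at least $(1-\tau)n$ elements. Any four elements of $B_0$ have at least $(1-\varepsilon)n$ common neighbors in $A_0$, and vice versa.

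Let $\alpha=a-a'$ be a longest element of $A_0-A_0$. Let $B_1\subseteq B_0$ be a set of $\lceil(1-3\tau)n\rceil$ common neighbors of $a$ and $a'$. A shortest nonzero difference $\beta$ in $B_1+B_1$ is a signed sum of four elements of $B_1$. Let $A'$ be the set of their common neighbors in $A_0$. Then $\alpha(B_1+B_1)+\beta A'\subseteq8P$, so \cref{lem:star} gives
\begin{equation}\label{eq:P}
n^2\ll n|B_1+B_1|\ll|P|.
\end{equation}
The span $W$ of $P$ contains $\beta(A'-A')$, so $t\geq\dim W\geq r$. Therefore $Q(\ba,\bb)\ll n^{-2-t/2}\leq n^{-2-r/2}$.

Now suppose that $Q(\ba,\bb)\geq n^{-2-r/2}/K$ with $2\leq K\leq n^c$. Then $t=\dim W=r$ and $|P|\ll Kn^2$, so $|B_1+B_1|\ll Kn$ by \eqref{eq:P}. In the same way, we find $A_1\subseteq A_0$ with $|A_1|=|B_1|$ and $|A_1+A_1|\ll Kn$.

Each $a\in A_1$ has at least $n/2$ neighbors in $B_1$. By Ruzsa covering, $aB_1$ is covered by $O(K)$ translates of $2P$. The same is true of $bA_1$ for each $b\in B_1$. Hence $A_1$ and $B_1$ satisfy \eqref{eq:basic} with $K^{O(1)}$ in place of $K$, and \cref{sec:zero} supplies the field $F$ and the coverings.

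As before, $[F:\Q]\geq r$. Given nonzero $g,g'\in B_1-B_1$, let $V$ be the span of the differences of the common neighbors of their four endpoints. Then $\dim V\geq r$, and both $gV$ and $g'V$ lie in $W$, so $gV=W=g'V$. Thus $W$ is a vector space over $F$, and $[F:\Q]\leq r$.
\end{proof}

\end{document}
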